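# Quasi-unipotence of transcendental separatrices and Brunella's alternative

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\mathcal F$ be a codimension one holomorphic foliation on a projective manifold which is not pulled back from a surface. We prove that every separatrix of a very general surface section either lies on an invariant algebraic hypersurface or has quasi-unipotent holonomy. Brunella's conjecture on $\mathbb P^n$ follows, in every degree, as soon as one codimension two singular component has an irrational eigenvalue ratio or is a saddle-node at its general point. We also prove the Cerveau–Lins Neto conjecture for foliations on $\mathbb P^n$ whose singularities in codimension two are reduced with convergent separatrices.

## 1. Introduction

Throughout, $\mathcal F$ is a singular codimension one foliation on a complex projective manifold $X$ of dimension at least three. It is a *pull-back* if it is the inverse image of a foliation on a surface under a dominant rational map. For $X=\mathbb P^n$ that surface is rational, so it can be taken to be $\mathbb P^2$. Cerveau [Ce2] discusses two conjectures about foliations on $\mathbb P^n$, $n\ge3$.

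* **Brunella's alternative.** $\mathcal F$ is a pull-back or has an invariant algebraic hypersurface.
* **The Cerveau–Lins Neto conjecture.** $\mathcal F$ is a pull-back or is transversely projective.

The second implies the first.

### Previous results

Cerveau [Ce2] proved that a foliation on $\mathbb P^3$ which is simple at every point of its singular curves is given by a closed rational form. Cerveau and Lins Neto [CL2] found a rational first integral when the 1-jet of the defining form vanishes nowhere. Both conjectures are known in degree at most three [CL2, CLP] and for members of pencils of foliations [Ce1, BP]. There are partial results in degree four [FM]. Pereira [Pe] proved that non-dicritical foliations on $\mathbb P^n$, $n\ge4$, have an invariant hypersurface.

These results restrict the degree, assume extra structure, or constrain the special points of the singular set. The results below do none of these.

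### New results

Call $f\in\mathrm{Diff}(\mathbb C,0)$ *quasi-unipotent* if some iterate of $f$ is holomorphically conjugate to
$$z\mapsto z(1-az^k)^{-1/k},\qquad a\in\mathbb C,\ k\ge1 .$$
The case $a=0$ gives the germs of finite order. Separatrices are convergent unless stated otherwise, and "irrational" means in $\mathbb C\setminus\mathbb Q$.

**Theorem A.** *Suppose $\mathcal F$ is not a pull-back. Let $S\subset X$ be a very general linear section of dimension two, and let $\sigma$ be a separatrix of $\mathcal F|_S$ which lies on no invariant algebraic hypersurface of $X$. Then the holonomy of $\sigma$ is quasi-unipotent. In particular, its Camacho–Sad index is rational. Moreover, $\sigma$ is not the weak separatrix of a saddle-node.*

This is a nonlinear counterpart of a theorem of Loray, Pereira and Touzet [LPT1, Theorem A]: a Zariski dense $\mathrm{SL}_2$-representation of a quasi-projective group which is not quasi-unipotent at infinity projectively factors through an orbicurve.

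Both kinds of quasi-unipotent holonomy occur. Blowing up a point of a transcendental leaf gives trivial holonomy. The tautological Riccati foliation over a Hilbert modular surface gives parabolic Möbius holonomy at the cusps.

**Theorem B.** *Let $\mathcal F$ be a foliation on $\mathbb P^n$, $n\ge 3$, and let $\mathcal F_0$ be its restriction to a very general plane. Brunella's alternative holds in each of the following cases.*

1. *Some separatrix of $\mathcal F_0$ has holonomy which is not quasi-unipotent. This happens, for example, if one singular point has nonzero eigenvalues with irrational ratio.*
2. *Some singular point of $\mathcal F_0$ is a saddle-node.*
3. *All singular points of $\mathcal F_0$ are non-dicritical generalized curves, that is, their reduction has no dicritical component and no saddle-node.*

**Theorem C.** *With the same notation, suppose that each singular point of $\mathcal F_0$ lying on $\operatorname{Sing}\mathcal F$ is reduced and has two convergent separatrices. Then $\mathcal F$ is a pull-back, or it is defined by a logarithmic form $\sum\lambda_i\,df_i/f_i$.*

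The convergence condition is automatic except at saddle-nodes. Apart from that condition, Theorem C extends Cerveau's theorem by dropping all hypotheses in codimension three.

We do not prove the conjectures in full. Theorem B says nothing when all separatrices are quasi-unipotent and neither (2) nor (3) applies.

### Method

The algebraicity criteria of Bost [Bo] and Bogomolov–McQuillan [BM] concern curves with ample normal bundle in a leaf. We treat the borderline case of a divisor $D$ of self-intersection zero in a transcendental leaf, and show that a multiple of $D$ moves.

The obstruction lies in the Picard groups of the thickenings of $D$, and has a unipotent, an abelian and a toric part. We remove the first by an $L^2$ argument on the whole leaf (§3), the second by Néron–Tate heights (§4), and the third by a $p$-adic convexity argument and Kronecker's theorem (§5).

## 2. Simple singularities

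In §§2–5, $X$ is a threefold. We use Cano's reduction theorem [Ca] and the formal normal forms of [CC]. After blowing up points and curves, there is an invariant simple normal crossing divisor $B$ with the following properties.

At each singular point $q$ there are $\tau\in\{2,3\}$ and formal coordinates in which $\mathcal F$ is defined by
$$\sum_{i\le\tau}\lambda_i\frac{dx_i}{x_i}+d\Big(\frac gu\Big),\qquad u=\prod_{i\le\tau}x_i^{P_i},\quad P\in\mathbb N^\tau. \tag{1}$$
Here $g$ is a unit if $P\ne0$, and $g=0$ if $P=0$. The $\lambda_i$ with $P_i=0$ satisfy no nontrivial linear relation with coefficients in $\mathbb N$. The germ of $B$ consists of $\tau$ or $\tau-1$ of the surfaces $x_i=0$, $i\le\tau$. If $\tau=2$, then $\mathcal F$ is analytically the product of a reduced plane singularity with a disc. These properties survive blowing up a double curve of $B$.

Call $q$ a *trace point* if $B$ has $\tau-1$ branches at $q$. Write $\Sigma_q$ for the remaining formal invariant surface. The trace points form a compact curve, locally equal to $\Sigma_q\cap B$. Its components are smooth.

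At a trace point, name the formal coordinates $\hat x,\hat y,\hat z$, so that $\Sigma_q=\{\hat z=0\}$ and $C=\{\hat y=\hat z=0\}$ is a chosen branch of the trace curve. Choose algebraic étale coordinates $x,y,z$ with $C=\{y=z=0\}$, and with $B=\{y=0\}$ or $B=\{xy=0\}$. Multiplying (1) by $u\hat z$ shows that $\mathcal F$ is defined by
$$c\,dz+b\,\frac{dy}y+a\,\frac{dx}x ,$$
where $a,b,c$ are regular at $q$ and $a,b$ vanish on $C$. Up to a common formal unit,
$$c|_C=\lambda_zu-P_zg,\qquad \partial_zb|_C=\lambda_yu-P_yg,\qquad \partial_za(q)=(\lambda_xu-P_xg)(q). \tag{2}$$
If $\tau=2$, put $\lambda_x=P_x=0$.

Call $q$ *irregular* if $P_z=0$ and $P\neq0$, and *logarithmic* otherwise. Formula (1) gives the Bott connection on the normal bundle of $\Sigma_q$. At a logarithmic point it has logarithmic poles. At an irregular point its connection form is $dt$ plus a closed logarithmic form, where $t=\text{unit}/u$.

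The next lemma goes back to Cano and Cerveau [CC].

**Lemma 2.1.** *Let $E$ be a connected component of the trace curve. If $\Sigma_q$ converges at one point of $E$, it converges at every point of $E$.*

*Proof.* Convergence is an open condition, and it is locally constant where $\tau=2$. Suppose $\tau=3$ at $q$, and that convergence holds along the punctured branch $C\setminus\{q\}$. There the surface is a graph $z=\sum_{m\ge1}\varphi_m(x)y^m$.

We show by induction that $\varphi_m$ is holomorphic at $x=0$. Invariance and the induction hypothesis imply that both
$$(mc+\partial_zb)|_C\,\varphi_m\qquad\text{and}\qquad c|_C\,x\varphi_m'+\partial_za|_C\,\varphi_m$$
are holomorphic at $0$. By (2), the factor in the first expression is a unit unless $P_y=P_z=0<P_x$. In that case it is not identically zero, so $\varphi_m$ is meromorphic. Also $c(q)=0\ne\partial_za(q)$, so the second expression rules out a pole.

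The series converges near a circle $|x|=r$, $y=0$. By the maximum principle it converges near $q$. ∎

The germs $\Sigma_q$ then glue to a smooth connected invariant analytic surface $\Sigma$, with $\Sigma\cap\operatorname{Sing}\mathcal F=E$. The curve $E=\bigcup D_i$ has simple normal crossings in $\Sigma$. The main technical result is the following.

**Theorem 2.2.** *Suppose $\mathcal F$ is not a pull-back and $\Sigma$ is Zariski dense in $X$. Then all points of $E$ are logarithmic, and the intersection matrix of $E$ in $\Sigma$ is negative definite.*

### The series at a logarithmic point

At a logarithmic point $c$ is a unit. Put $A=-b/c$. By (2),
$$A\equiv\lambda z \pmod{(y,z^2)},$$
where $\lambda$ is $-\lambda_y/\lambda_z$ or $-P_y/P_z$. In particular $\lambda\notin\mathbb Q_{>0}$.

Let $Y$ be a small affine chart, put $V=C\cap Y$, and let $K$ be a finitely generated field of definition. A function $f\in K[Y]$ has Taylor coefficients
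$$f_{rs}=\frac{\partial_y^r\partial_z^sf}{r!\,s!}\Big|_V\in K[V].$$
The surface is the graph of $\varphi=\sum_{m\ge1}\varphi_my^m$, where $y\,\partial_y\varphi=\sum A_{rs}y^r\varphi^s$. Solving recursively gives
$$\varphi_m=\sum_T\ \prod_{\nu\in T}\frac{A_{r_\nu s_\nu}}{w_\nu-\lambda}. \tag{3}$$
Here $T$ runs over planar rooted trees. A vertex $\nu$ has $s_\nu$ children and a label $r_\nu\ge0$, with $r_\nu\ge1$ or $s_\nu\ge2$. Its weight $w_\nu$ is the sum of the labels in its subtree, and the root has weight $m$.

Weights increase strictly towards the root. Each tree has at most $2m$ vertices, of which at most $m/j$ have weight $j$. The number of trees is $e^{O(m)}$.

Call an absolute value on $K$ *admissible* if it restricts to a $p$-adic Gauss norm on $\mathbb Q(t_1,\dots,t_d)$, for some prime $p$ and some transcendence basis $t$.

**Lemma 2.3.** *The series $\varphi$ converges near $V$ for every complex embedding of $K$ and for every admissible absolute value.*

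*Proof.* On a compact or affinoid subset of $V$ we have $\|A_{rs}\|\le C^{r+s}$. So it suffices to bound $\prod_\nu|w_\nu-\lambda|^{-1}$ by $e^{O(m)}$. Over $\mathbb C$ this is clear.

In the admissible case we use Siegel's counting argument for small divisors. Let $F\in\mathbb Z[t][T]$ be a minimal polynomial of $\lambda$. For integers $j\ge1$ we have $F(j)\ne0$, hence
$$|j-\lambda|\ge c|F(j)|\ge c'j^{-\deg F}.$$
For $e\ge1$ put $J_e=\{j\ge1:|j-\lambda|\le|p|^e\}$ and $N_e=\min(p^e,\min J_e)$. Then $\sum_e1/N_e<\infty$.

Mark the vertices whose weight lies in $J_e$. A marked vertex with no marked descendant has weight at least $N_e$. A marked vertex with exactly one maximal marked descendant exceeds that descendant in weight by at least $N_e$. These contributions use disjoint sets of labels, so there are at most $m/N_e$ vertices of these two kinds. The other marked vertices are branch points of the marked forest, and are fewer than its leaves.

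Thus at most $2m/N_e$ vertices are marked, and the product is at most $|p|^{-2m(1+\sum 1/N_e)}$. ∎

## 3. The leaf as a complete Kähler surface

In §§3–5, $\Sigma$ is Zariski dense. The first assertion below rests on a known Hodge index theorem for complete Kähler manifolds of infinite volume; see Dingoyan [Di], and compare [NR]. We also need its equality case.

**Proposition 3.1.** *Every divisor $D$ supported on $E$ satisfies $D^2\le0$. If $D^2=0$, then on each thickening $kE$ the bundle $\mathcal O_\Sigma(D)$ admits constant transition functions of modulus one.*

*Proof.* Let $L$ be the leaf containing $\Sigma\setminus E$. Glue $L$ and $\Sigma$ along $\Sigma\setminus E$. This gives a connected complex surface $M$, injectively immersed in $X$.

*A complete metric.* Fix a Kähler form $\omega_X$. Take a quasi-plurisubharmonic function $\psi\le-2$ on $X$ which is smooth off $\operatorname{Sing}\mathcal F$ and has logarithmic poles along it. Let $U$ be a compact neighbourhood of $E$ in $\Sigma$. Inside $U$, replace $\psi|_M$ by a regularized maximum of $\psi$ and a large negative constant.

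The result is a smooth function $\psi_M\le-2$ with $dd^c\psi_M\ge-C\omega_X$. Put
$$\omega_M=(C+1)\omega_X-dd^c\log(-\psi_M)\ \ge\ \omega_X+\frac{d\psi_M\wedge d^c\psi_M}{\psi_M^2}.$$
A path of finite length converges in $X$, and $\psi_M$ is bounded along it. If the path keeps returning to $U$, it converges in $M$. Otherwise its limit is a regular point of $\mathcal F$, so it eventually stays in one plaque and again converges in $M$. Hence $\omega_M$ is complete.

*The volume is infinite.* Otherwise $L$ would contain only finitely many plaques of each small flow box. It would then be closed analytic in $X\setminus\operatorname{Sing}\mathcal F$, and so algebraic by Remmert–Stein and Chow.

*Small curvature.* On a complete manifold, $L^2$ harmonic functions are constant. Here they therefore vanish, so $\Delta C_c^\infty(M)$ is dense in $L^2(M)$.

Choose a metric on $\mathcal O_M(D)$ with compactly supported curvature form $\Theta$. By density there are $f_j\in C_c^\infty(M)$ such that $\Theta_j=\Theta+dd^cf_j$ has trace tending to $0$ in $L^2$. By Stokes' theorem and linear algebra, with suitably normalized volume form,
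$$D^2=\int_M\Theta_j\wedge\Theta_j=\|\operatorname{tr}\Theta_j\|^2-\|\Theta_j\|^2 .$$
So $D^2\le0$, and if $D^2=0$ then $\Theta_j\to0$ in $L^2$.

*Flatness.* Assume $D^2=0$. Cover $E$ by finitely many small open sets $U_\alpha$ with contractible intersections. Choose logarithms $\ell_{\alpha\beta}$ of the transition functions.

On $U_\alpha$ the form $\Theta_j$ has a potential tending to $0$ in $L^2$. It differs from the weight of the $j$-th metric by the real part of a holomorphic function. Hence there are holomorphic functions $F_{j,\alpha}$ and real constants $c_{j,\alpha\beta}$ with
$$F_{j,\alpha}-F_{j,\beta}+ic_{j,\alpha\beta}\longrightarrow\ell_{\alpha\beta}$$
locally uniformly.

Restrict to $kE$. In the Fréchet space of Čech 1-cochains of $\mathcal O_{kE}$ the coboundaries are closed, because $H^1(\mathcal O_{kE})$ is finite-dimensional. Their sum with the finite-dimensional space of imaginary constant cochains is closed too. So $\ell$ belongs to that sum. ∎

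**Corollary 3.2.** *Let $D\ne0$ be a connected effective divisor supported on $E$, with $\mathcal O_\Sigma(D)|_{D_{\rm red}}$ trivial. Then $\mathcal F$ is a pull-back.*

*Proof.* We have $D^2=0$, so $\mathcal O(D)|_{kD}$ is unitary flat for each $k$. By the maximum principle, a nowhere vanishing section on $D_{\rm red}$ is flat. Thus the monodromy is trivial, and $\mathcal O(-D)|_{kD}$ is trivial for every $k$.

The spaces $H^0(\mathcal O(-D)|_{kD})$ are finite-dimensional, so they satisfy the Mittag-Leffler condition. We obtain a function $w$ on the formal completion $\widehat\Sigma$ along $D$ whose divisor is $D$.

The graph of $w$ is a flat formal family of subschemes of $X$. It defines an arc $\operatorname{Spec}\mathbb C[[w]]\to\operatorname{Hilb}(X)$. The corresponding projective scheme over $\mathbb C[[w]]$ has completion $\widehat\Sigma$, so it is regular and connected. Its generic fibre is thus a smooth integral curve. This curve is tangent to $\mathcal F$, because the defining form vanishes on $\widehat\Sigma$.

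Let $Z$ be the Zariski closure of the arc. The universal curve over $Z$ is integral, and its general fibre is tangent to $\mathcal F$. Its image in $X$ contains $\widehat\Sigma$, so it is all of $X$.

Thus $X$ is covered by algebraic curves tangent to $\mathcal F$. A foliation is the pull-back of a foliation on the quotient by its algebraic part [LPT2, §2], and here that quotient has dimension at most two. ∎

### First reductions for Theorem 2.2

Suppose $E$ has an irregular point. The local meromorphic functions $t$ in the Bott connection are well defined up to adding holomorphic functions. Their polar divisors therefore glue to an effective divisor $I\neq0$. Since $t=\text{unit}/u$, they also give a nowhere vanishing section of $\mathcal O(I)|_{I_{\rm red}}$. Corollary 3.2, applied to a connected component of $I$, shows that $\mathcal F$ is a pull-back.

So all points of $E$ are logarithmic. Assume from now on that $E$ is not negative definite. It is connected and negative semidefinite, so the kernel of its intersection form is spanned by a divisor
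$$D=\sum a_iD_i,\qquad a_i\in\mathbb Z_{>0}.$$
By Corollary 3.2, it remains to prove that $\mathcal O(D)|_E$ is torsion.

Let $H$ be very ample on $X$. Since $D\cdot D_i=0$, we have $h^0(D,H^n(-jD))=O(n)$ uniformly in $j$. Therefore
$$\text{vanishing on } kD \text{ imposes } O(nk)\text{ conditions on }H^0(X,H^n). \tag{4}$$
We enlarge $K$ so that it defines the finitely many algebraic objects used below.

## 4. The abelian part

**Proposition 4.1.** *For each $i$, the class $\vartheta=\mathcal O(D)|_{D_i}\in\operatorname{Pic}^0(D_i)$ is torsion.*

*Proof.* Take a chart $Y$ as in (3) such that $V=Y\cap D_i$ contains no node of $E$. We may assume that $Y$ is the complement of a hyperplane section for $H$, with affine coordinates $\xi_1,\dots,\xi_r$.

**Step 1: sizes.** Choose $\zeta\in K[V]$ such that $K[V]$ is finite and free over $K[\zeta]$, and fix a basis. Choose a finitely generated ring $R$ with fraction field $K$ which contains:

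* a transcendence basis $t_1,\dots,t_d$ and the number $\lambda$;
* the coefficients of polynomials in $\xi$ representing $A$, $\partial_y\xi_l$ and $\partial_z\xi_l$;
* the coefficients expressing $1$ and multiplication by each $\xi_l$ in the chosen basis.

An element has *size at most $S$* if it is an integer polynomial in the $\xi_l$ and in fixed generators of $R$, of degree at most $S$, whose coefficients have absolute values summing to at most $e^S$. Its restriction to $V$ then has coordinates in $R[\zeta]$ of degree $O(S)$, with coefficients of size $O(S)$.

The derivatives of order $j$ of $A$ and of the $\xi_l$ have size $O((j+1)\log(j+2))$. Restrict a monomial of degree at most $n$ in $\xi$ to $\Sigma$, and expand it in $y$. Let $k\ge\max(n,2)$ and $m\le k$.

By (3), the coefficient of $y^m$ is a sum over $e^{O(k)}$ forests. In each term the total order of differentiation is at most $3k$, and the denominator $j-\lambda$ occurs at most $k/j$ times. So all denominators are cleared by
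$$\delta_k=(3k)!\prod_{j\le k}(j-\lambda)^{\lfloor k/j\rfloor}.$$
After multiplication by $\delta_k$, the coefficient has size $O(k\log^2k)$.

**Step 2: an auxiliary polynomial.** Choose $N\ge cn^3$ monomials of degree at most $n$ that are linearly independent on $Y$. Put $k_0=\lfloor\varepsilon n^2\rfloor$. Ask that a linear combination $Q$ of these monomials vanish to order $k_0$ along $D_i$ in $\Sigma$.

By (4), this is a linear system of rank $\rho=O(\varepsilon n^3)$. By Step 1, it is equivalent to $\rho$ equations with coefficients in $R$ of size at most $S$, where $S$ is a constant multiple of $k_0\log^2k_0$.

There are at least $\exp(cS^{d+1})$ elements of $\mathbb Z[t]$ of size at most $S$. There are at most $\exp(CS^{d+1})$ elements of $R$ of size at most $3S$, as one sees by using a basis of $K$ over $\mathbb Q(t)$. Fix $\varepsilon$ so small that $cN>C\rho$. The pigeonhole principle gives a solution $Q\neq0$ with coefficients of size $O(S)$.

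Since $\Sigma$ is Zariski dense, $Q|_\Sigma$ has finite order $k\ge k_0$ along $D_i$. Let $f\in K[V]\setminus\{0\}$ be $\delta_k$ times its leading coefficient. Then $f$ has size $O(k\log^2k)$.

**Step 3: the divisor of $f$.** View $Q$ as a section of $H^n$. Write its divisor on $\Sigma$ as $\sum k_jD_j+Z$, where $Z$ is effective and contains no $D_j$.

The numbers $Z\cdot D_l$ are nonnegative, and $\sum a_lZ\cdot D_l=nH\cdot D$. So each is $O(n)$, and therefore $(\sum k_jD_j)\cdot D_l=O(n)$. As the kernel of the intersection form is $\mathbb RD$,
$$k_j=\frac{a_j}{a_i}\,k+O(n).$$

Let $q_1,\dots,q_b$ be the zeros of $f$ in $V$, with multiplicity. They form the part of $Z|_{D_i}$ lying in $V$, so $b=O(n)$. The rest of $Z|_{D_i}$ lies on the fixed finite set $D_i\setminus V$. Fix a base point $o\in D_i(K)$. Restricting the linear equivalence $\sum k_jD_j+Z\sim nH$ to $D_i$ gives
$$\frac k{a_i}\,\vartheta=-\sum_{l=1}^b[q_l-o]+\eta\qquad\text{in }\operatorname{Pic}^0(D_i)\otimes\mathbb Q. \tag{5}$$
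Here $\eta$ is a combination of finitely many fixed classes with coefficients $O(n)$.

**Step 4: heights.** We use Moriwaki's heights over $K$, for a big polarization [Mo, §3]. For a number field these are the usual heights. They have the following properties.

* The height on projective space is a sum and integral of the terms $\log\max_j|x_j|_v$ over places $v$, with finite total archimedean mass.
* Heights attached to line bundles are additive and functorial up to bounded functions, and are bounded below for ample bundles.
* The Néron–Tate height $\hat h$ is a nonnegative quadratic form vanishing exactly on torsion points.

The norm of $f$ to $K[\zeta]$ has roots $\zeta(q_l)$ and coefficients of size $O(k\log^2k)$. Gauss's lemma and Mahler's inequality, applied at each place, give
$$\sum_lh(\zeta(q_l))=O(k\log^2k).$$
Since $\zeta^*\mathcal O(1)$ is ample on $D_i$, it follows that $\sum_l\hat h(q_l-o)=O(k\log^2k)$.

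Apply the seminorm $\hat h^{1/2}$ to (5), and use Cauchy–Schwarz:
$$k\,\hat h(\vartheta)^{1/2}=O\big(n+\sqrt{nk}\,\log k\big).$$
We have $k\ge\lfloor\varepsilon n^2\rfloor$. Dividing by $k$ and letting $n\to\infty$ gives $\hat h(\vartheta)=0$. ∎

## 5. The toric part

Replace $D$ by a multiple, so that each $\mathcal O(-D)|_{D_i}$ has a nowhere vanishing section $\theta_i$. Comparing these sections at the nodes defines a character
$$\chi:H_1(\text{dual graph of }E,\mathbb Z)\longrightarrow K^*.$$
We must prove that $\chi$ has finite order. We may assume that $E$ has nodes.

The next argument is a non-archimedean relative of Ueda's pseudoconcavity theorem for nodal curves [Ue].

**Proposition 5.1.** *We have $|\chi|=1$ for every admissible absolute value.*

*Proof.* Work with Berkovich spaces over a complete algebraically closed extension of $K$, and put $v=-\log|\cdot|$. By Lemma 2.3, the formal surface defines a smooth analytic surface $\Sigma^{\rm an}$ along $E^{\rm an}$. Give $H$ the metric induced by its projective embedding.

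By (4), there is a sequence of nonzero sections $s\in H^0(X,H^n)$ vanishing on $kD$, with $n/k\to0$. We study a level set of $\|s\|$. All the charts below are independent of $s$.

**Charts at the nodes.** At a node $e\in D_i\cap D_j$ choose a small bidisc, rescaled to $|x|,|y|\le1$, with $D_i=\{y=0\}$ and $D_j=\{x=0\}$. Trivialize $H$ isometrically there. We may assume that $\theta_i$ is $x^{a_j}y^{a_i}$ times a unit of constant valuation $b_{e,i}$, and likewise for $\theta_j$. The valuation of $\chi$ on a cycle is then, up to sign, $\sum(b_{e,i}-b_{e,j})$.

Write $s=\sum s_{lm}x^ly^m$, and put
$$u_e(\xi,\eta)=\min_{l,m}\big(v(s_{lm})+l\xi+m\eta\big),\qquad \xi,\eta\ge0 .$$
This function is concave.

**Charts along the components.** Let $V_i$ be $D_i$ minus the nodes. It is a smooth affine curve. So it has a common affine étale neighbourhood in $X$ and in its normal bundle in $X$. (Apply henselian lifting [El] to an affine Jouanolou torsor over $X$.)

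Consequently a neighbourhood of $V_i^{\rm an}$ in $\Sigma^{\rm an}$ is isomorphic to a neighbourhood of the zero section in its normal line bundle $N_i$. The bundle $H$ is identified with the pull-back of $H|_{V_i}$, isometrically on thin tubes over affinoids. Give $N_i$ the metric for which the section $\theta_i$ of $N_i^{-a_i}$ has norm one. Expand
$$s=\sum_{m\ge ka_i}s_m,\qquad s_m\in H^0(V_i,H^n\otimes N_i^{-m}).$$

Choose a skeleton of $D_i^{\rm an}$ with a ray towards each node. After shrinking the bidiscs, the ray towards $e$ is parametrized by $\xi=v(x)\ge0$. Let $\Gamma_i$ be the finite connected graph obtained by cutting each ray at its point $p_{e,i}$ where $\xi=0$.

For large $h$, and $p$ in a slight extension of $\Gamma_i$ along the rays, define
$$U_i(p,h)=\min_m\Big(-\log\|s_m\|(p)+\frac{mh}{a_i}\Big).$$
Near $|x|=1$ the two charts differ by $x'=x+O(y)$, $y'=y+O(y^2)$. Such a change preserves Gauss norms when $|y|$ is small. Hence, for small $\xi\ge0$ and large $\eta$,
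$$u_e(\xi,\eta)=U_i(\xi,\ b_{e,i}+a_j\xi+a_i\eta). \tag{6}$$
Fix $h_0$ larger than all the $b_{e,i}$, and so large that these statements hold for $h\ge h_0-1$.

**The level set.** Put $c=\max_i\max_{\Gamma_i}U_i(\cdot,h_0)$. The level set $U_i=c$ is the graph of
$$\phi_i=\max_m\frac{a_i}m\big(c+\log\|s_m\|\big).$$
We have $\phi_i\ge h_0$ on $\Gamma_i$, with equality somewhere for some $i$. By convergence, only finitely many $m$ contribute, so $\phi_i$ is piecewise linear.

The section $s_m^{a_i}\theta_i^{-m}$ of $H^{na_i}$ is regular on $V_i$. By the slope formula [BPR], the outgoing slopes of $\log\|s_m\|$ along the skeleton sum to at least $-n\kappa(p)$ at each point $p$. Here $\kappa\ge0$ is a fixed function of finite support, given by the curvature of $H$.

A lower bound of this kind passes to maxima. So the outgoing slopes of $\phi_i$ at $p$ sum to at least $-(n/k)\kappa(p)$. Let $\sigma_{e,i}$ be the slope of $\phi_i$ at $p_{e,i}$ in the direction of the node. Summing over $\Gamma_i$ gives
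$$\sum_{e\in D_i}\sigma_{e,i}\ge-O(n/k). \tag{7}$$

Put $\alpha_{e,i}=\phi_i(p_{e,i})-b_{e,i}>0$. By (6), the boundary of the convex set $\{u_e\ge c\}$ leaves the axes at $(0,\alpha_{e,i}/a_i)$ and $(\alpha_{e,j}/a_j,0)$. Its initial slope is $(\sigma_{e,i}-a_j)/a_i$, and this is at most the slope of the chord joining the two points. Thus
$$\sigma_{e,i}\le a_j\Big(1-\frac{\alpha_{e,i}}{\alpha_{e,j}}\Big). \tag{8}$$
Multiply (7) by $a_i$, sum over $i$, and apply (8):
$$\sum_e a_ia_j\frac{(\alpha_{e,i}-\alpha_{e,j})^2}{\alpha_{e,i}\,\alpha_{e,j}}\le O(n/k).$$

**The limit.** It follows that $\alpha_{e,i}/\alpha_{e,j}\to1$. Then (7) and (8) give $\sigma_{e,i}\to0$.

The Laplacian of $\phi_i$ on $\Gamma_i$ has total mass zero, and its negative part now tends to zero. So its total variation tends to zero, and so does the oscillation of $\phi_i$ on the fixed graph $\Gamma_i$.

Some $\phi_i$ takes the value $h_0$. Since $E$ is connected and the ratios tend to $1$, all the $\phi_i$ stay bounded. Therefore $\alpha_{e,i}-\alpha_{e,j}\to0$. Summing around a cycle of the dual graph gives $\sum(b_{e,i}-b_{e,j})=0$. ∎

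**End of the proof of Theorem 2.2.** Let $\gamma$ be a value of $\chi$. If $\gamma$ were transcendental, a transcendence basis containing $\gamma/p$ would contradict Proposition 5.1. So $\gamma$ is algebraic. Every finite place of $\mathbb Q(\gamma)$ extends to an admissible absolute value, so $\gamma$ is an algebraic integer.

Now embed $K$ in $\mathbb C$ in any way. The conjugate formal surface is Zariski dense, and it converges by Lemma 2.3. By Proposition 3.1 the conjugate of $\mathcal O(D)|_E$ is unitary flat. Each $\theta_i$ then has constant norm, so the corresponding conjugate of $\gamma$ has modulus one.

By Kronecker's theorem $\gamma$ is a root of unity. Hence $\mathcal O(D)|_E$ is torsion, and Corollary 3.2 makes $\mathcal F$ a pull-back. This contradiction proves the theorem. ∎

## 6. Proof of Theorem A

**Lemma 6.1.** *If $E$ is negative definite in $\Sigma$, the holonomy $f_i$ of $\Sigma\setminus E$ around each $D_i$ is quasi-unipotent.*

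*Proof.* Let $G_i$ be the fundamental group of the punctured tube around $D_i$ minus the nodes. The meridian $m_i$ is central in $G_i$. In the abelianization of $G_i$ we have Mumford's relation
$$D_i^2\,m_i+\sum_{e\in D_i}m_e=0, \tag{9}$$
where $m_e$ is the meridian of the other branch at the node $e$. Since the intersection matrix is nonsingular, all the multipliers $f_i'(0)$ are roots of unity.

For a germ $f$ with $f'(0)^N=1$, put $\mathbf v(f)=N^{-1}\log f^N$. This is a formal vector field of order at least two. It vanishes exactly when $f$ has finite order.

Suppose $\mathbf v_i=\mathbf v(f_i)\ne0$. The formal diffeomorphisms preserving $\mathbf v_i$ form the product of its flow with a finite cyclic group. Hence $\mathbf v$ induces a homomorphism $G_i\to\mathbb C\mathbf v_i$.

Let $E'$ be the connected component containing $D_i$ of the union of those $D_j$ with $\mathbf v_j\neq0$. The lines $\mathbb C\mathbf v_j$ agree at the nodes of $E'$. They therefore form a rank one local system on the part of $\Sigma\setminus E$ near $E'$.

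Suppose this local system is unitary, and put $r_j=\|\mathbf v_j\|>0$. Then (9) and the triangle inequality give $(\sum_{E'}r_lD_l)\cdot D_j\ge0$ for every $D_j\subset E'$. This contradicts negative definiteness.

So some holonomy germ $g$ satisfies $g^*\mathbf v_i=c\,\mathbf v_i$ with $|c|\ne1$. If $\mathbf v_i$ has order $k+1$, then $c=g'(0)^k$. By Koenigs' theorem $g$ is linear in some holomorphic coordinate. In that coordinate $\mathbf v_i=az^{k+1}\partial_z$, and so $f_i$ is quasi-unipotent. ∎

**Lemma 6.2.** *Let $\dim X=n\ge3$, and suppose $\mathcal F$ is not a pull-back. Then its restriction to a very general three-dimensional linear section is not a pull-back. Moreover, every invariant algebraic curve on a very general surface section $S$ lies on an invariant algebraic hypersurface of $X$.*

*Proof.* Let $\pi:X\dashrightarrow Y$ be the quotient by the algebraic part of $\mathcal F$ [LPT2, §2]. It contracts every algebraic curve tangent to $\mathcal F$ through a very general point. By hypothesis $m=\dim Y\ge3$. So $\pi$ is generically finite on a general threefold section, which proves the first assertion.

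Let $C\subset S$ be an irreducible invariant curve. Work over a countable algebraically closed field of definition of $\mathcal F$. The pair $(S,C)$ is then the generic member of a family which dominates the space of linear sections. Its curves sweep out an irreducible subvariety $W$, of codimension at most one because $W\cap S\supset C$.

If $W$ is a hypersurface, then $W\cap S$ is irreducible and tangent to $\mathcal F$ for general $S$. Hence $W$ is invariant.

If $W=X$, then $C$ is contracted by $\pi$ and meets the open set where $\pi$ is smooth. Pairs of distinct points in one fibre of that open set form a variety of dimension $2n-m$. Containing a given pair imposes $2(n-2)$ conditions on $S$. So the pairs in a general $S$ form a set of dimension at most $4-m\le1$. But $C$ supplies a two-dimensional set of such pairs, a contradiction. ∎

*Proof of Theorem A.* A general $S$ is transverse to $\mathcal F$ outside a finite set. By Lemma 6.2, the separatrix $\sigma$ lies on no algebraic curve. Also $S$ lies in a smooth threefold section on which $\mathcal F$ is not a pull-back. Replace $X$ by this threefold. Then $\sigma$ lies on no invariant algebraic surface, since such a surface would cut $S$ in a curve.

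Apply Cano's theorem and lift $\sigma$. Blow up double curves of $B$ until the origin $q$ of $\sigma$ lies on at most one component of $B$. This process stops, because each step lowers the local intersection number of $\sigma$ with $B$. These modifications preserve the holonomy of $\sigma$. They change the Bott connection along $\sigma$ only by a meromorphic gauge transformation.

If $q$ is a regular point, the holonomy is trivial and the connection has no pole.

Otherwise $q$ is a trace point with $\tau=2$. The product structure shows that $\Sigma_q$ converges and contains $\sigma$. The surface $\Sigma$ given by Lemma 2.1 is Zariski dense. By Theorem 2.2 and Lemma 6.1, its meridians have quasi-unipotent holonomy. The holonomy of $\sigma$ is a power of one of them.

In both cases the Bott connection along $\sigma$ has at most a simple pole. This excludes the weak separatrix of a saddle-node. Finally, the multiplier of the holonomy is $\exp(2\pi i\,\mathrm{CS}(\sigma))$, so the Camacho–Sad index is rational. ∎

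## 7. Foliations on projective space

We use the Baum–Bott, Camacho–Sad and GSV indices; see [Br1, Br2]. If $\mathcal F_0$ has degree $d$ and $A_0$ is a reduced invariant curve of degree $a$, then
$$\sum\mathrm{BB}=(d+2)^2,\qquad\sum\mathrm{CS}(A_0)=a^2,\qquad\sum\mathrm{GSV}(A_0)=a(d+2-a). \tag{10}$$

*Proof of Theorem B.* Suppose $\mathcal F$ is not a pull-back and has no invariant hypersurface. Case (1) contradicts Theorem A directly.

In case (2), Theorem A makes the strong holonomy of the saddle-node quasi-unipotent. It is also tangent to the identity and nontrivial. Roots tangent to the identity are unique, so it is conjugate to the strong holonomy of $x^{k+1}dy-y\,dx$ for some $k$.

The strong holonomy determines a saddle-node up to analytic equivalence [MR]. So the weak separatrix converges, which contradicts the last assertion of Theorem A.

In case (3), let $S_1,\dots,S_r$ be the separatrices at a singular point. Their indices are rational by Theorem A. Reduce the singularity. Apply the Camacho–Sad formula successively, starting from the ends of the exceptional tree. This shows that all the eigenvalue ratios are rational, and hence negative.

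The dual graph of the total transform of $\bigcup S_j$ is a tree. So we can give its components weights $r_C>0$ such that the index of $C$ at $C\cap C'$ is $-r_{C'}/r_C$. By Camacho–Sad, $\sum r_CC$ is the pull-back of $\sum r_jS_j$. Thus the curves $S_j=\{f_j=0\}$ have the same indices as they have for the form $\sum r_j\,df_j/f_j$.

For a non-dicritical generalized curve, BB equals the Camacho–Sad index of the union of the separatrices [Br1]. Therefore
$$\mathrm{BB}=-\sum_{j<l}\frac{(r_j-r_l)^2}{r_jr_l}\,S_j\cdot S_l\le0 .$$
This holds at every singular point, contradicting (10). ∎

*Proof of Theorem C.* Suppose $\mathcal F$ is not a pull-back. It then has no rational first integral, so by the Darboux–Jouanolou theorem it has finitely many invariant hypersurfaces. Let $\{f=0\}$ be their reduced union, of degree $a\ge0$, and let $A_0$ be its plane section. By (10),
$$(d+2-a)^2=\sum_q\epsilon_q,\qquad \epsilon_q=\mathrm{BB}_q-\mathrm{CS}_q(A_0)-2\,\mathrm{GSV}_q(A_0).$$
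We check that every $\epsilon_q\le0$.

* Suppose $q\notin\operatorname{Sing}\mathcal F$. Then $\mathcal F_0$ is locally defined by an exact form with an isolated zero, and $q\notin A_0$ by Bertini. So $\epsilon_q=0$.
* Suppose $q$ is nondegenerate with eigenvalue ratio $\lambda$, so that $\mathrm{BB}_q=\lambda+\lambda^{-1}+2$. If $A_0$ contains both separatrices, then $\epsilon_q=0$. Otherwise $\lambda$ is rational by Theorem A, and negative because $q$ is reduced. Then $\epsilon_q=\lambda^{\pm1}<0$ if $A_0$ contains one separatrix, and $\epsilon_q=(\lambda+1)^2/\lambda\le0$ if it contains neither.
* Suppose $q$ is a saddle-node of multiplicity $k+1$ and weak index $\mu$, so that $\mathrm{BB}_q=2k+2+\mu$. By Theorem A, $A_0$ contains the weak separatrix. The pair $(\mathrm{CS},\mathrm{GSV})$ is $(\mu+2,k)$ if $A_0$ also contains the strong separatrix, and $(\mu,k+1)$ if not. In both cases $\epsilon_q=0$.

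Hence $a=d+2$. We conclude as in [CL1]. Let $\omega$ be the homogeneous form defining $\mathcal F$. Then $\omega/f$ is a rational 1-form on $\mathbb P^n$. Its restriction to a very general plane has logarithmic poles along the nodal curve $A_0$, so it is closed by Deligne's theorem.

Therefore $\omega/f$ is closed. Since it has simple poles, it equals $\sum\lambda_i\,df_i/f_i$. ∎
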